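\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\vskip.12in\noindent{\bf #1}\ }
\begin{document}

\begin{center}
{\Large\bf Finding a Randomly Planted Clique of Size $\sqrt n$\\[3pt] in an Arbitrary Host Graph}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study Feige's model in which a clique is planted on $k$ uniformly random vertices of an $n$-vertex graph that is fixed in advance and unknown to the algorithm. When the maximum degree of this host graph is at most $(1-p)n$, for a constant $p>0$, earlier work finds a constant fraction of a clique of size $k=\Omega(n)$. We give a polynomial time algorithm that, for every such host and every $k=\Omega(\sqrt n)$, returns a list containing the planted clique. This matches the order of the best known threshold for the host $G(n,1/2)$, although no edge of our host is random. The result extends to dense subgraphs and submatrices planted in arbitrary bounded matrices. The algorithm combines coordinate selection and a principal component filter with a barrier potential that cancels the structure of the host. We also show that a list of polynomial size is unavoidable.
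\end{abstract}

\section{Introduction}

The planted clique problem of Jerrum (1992) and Ku\v{c}era (1995) is a standard test case for the recovery of a sparse signal from a high dimensional matrix. A clique is placed on $k$ random vertices of the random graph $G(n,1/2)$, and the task is to find it. Alon, Krivelevich and Sudakov (1998) did this in polynomial time for $k\ge a\sqrt n$, for every fixed $a>0$. The constants and running times have since been improved, for instance by Deshpande and Montanari (2015) and Kunisky and Mao (2026). No polynomial time algorithm is known for $k=o(\sqrt n)$, and Barak \textit{et al.} (2019) give evidence that the exponent $1/2$ cannot be lowered.

These algorithms rely on the independence of the edges, and much work has asked how much of it is needed. The following relaxations are representative.
\begin{itemize}
\item \textit{Monotone deletions:} An adversary removes edges outside the clique. Feige and Krauthgamer (2000) showed that size of order $\sqrt n$ still suffices.
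\item \textit{Adversarial location:} The graph is random, but an adversary decides where the clique goes. Feige and Grinberg (2020) extended the algorithms for size $\sqrt n$ to this case.
\item \textit{Arbitrary edges away from the clique:} In the model of Feige and Kilian (2001) only the edges leaving the clique are random, and the adversary may delete some of them. Buhai, Kothari and Steurer (2023) reach size $n^{1/2+\epsilon}$. Without deletions, B{\l}asiok, Buhai, Kothari and Steurer (2024) reach order $\sqrt n\log^2n$, and Guruswami and Wang (2025) reach order $\sqrt{n\log n}$.
\end{itemize}
In each case the edges leaving the clique come from independent coin tosses. Feige (2021) introduced a model that has no random edges at all:
\begin{itemize}
\item[(*)] an adversary fixes a \textit{host} graph on $n$ vertices; a set $S$ of $k$ vertices is then drawn uniformly at random and turned into a clique; only the resulting graph is observed.
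\end{itemize}
David and Feige (2016) studied related models for coloring. The host may be a geometric graph, an algebraic graph, or a union of many other cliques of size $k$. It may have a number of eigenvalues of order $n^2/k^2$ that are as large as the one created by $S$.

The basic question about (*) is how large $k$ must be for the clique to be found efficiently. The best result we know of is due to Agrimonti, Bressan and d'Orsi (2025). For hosts of maximum degree at most $(1-p)n$ and for $k=cn$, they find a clique of size $(c/3)^{O(1/c)}n$ in almost linear time. For the same hosts one can also guess $O(\log n)$ vertices of $S$ and take their common neighbors. This takes time $(n/k)^{O(\log n)}$, which is polynomial only when $k$ is proportional to $n$.

In this paper we show that, for these hosts, size of order $\sqrt n$ is enough. Theorem 1 shows that $S$ is not identifiable, so that the answer has to be a list of polynomial size. Theorem 2 computes a list containing $S$ in time
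\[
n^{O(1+\log_+(n/k^2))},\qquad \log_+x=\max\{\log x,0\}.
\]
Up to the constant in the exponent, this is the best running time known for $G(n,1/2)$. As $G(n,1/2)$ is one of the admissible hosts, a polynomial time algorithm for some $k=o(\sqrt n)$ would break the planted clique barrier itself. Hosts whose edge density tends to one are not covered here.

The algorithm shares the idea of a preliminary estimate used as a filter with the augmented sparse PCA of Paul and Johnstone (2012). They select coordinates by a crude statistic, compute principal components from the selected coordinates, and apply these as a filter to the covariances with the other coordinates. Our scheme has a similar outline. The difficulty here is that the wrongly selected coordinates carry arbitrary structure, where theirs carry white noise. We cancel this structure by giving \textit{negative} weights to some members of a random control sample. The weights are chosen with the barrier function of Batson, Spielman and Srivastava (2012), whose slope we cap so that the eigenvalues created by $S$ can cross the barrier. Srivastava and Vershynin (2013) used that barrier to avoid logarithmic losses for random vectors, and Cohen, Musco and Pachocki (2016) used it, and ridge leverage scores, in an online setting.

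\section{Model}

Let $V=\{1,\ldots,n\}$. Let $H$ and $H'$ be unknown symmetric $n\times n$ matrices with entries in $[0,1]$, and put $D=H'-H$. Let $S$ be a uniformly random $k$-subset of $V$, with indicator vector $\sigma$. Its members are called \textit{planted}. We know $k$, and we observe
\begin{equation}\label{model}
Y_{uv}=H_{uv}+\sigma_u\sigma_vD_{uv},\qquad u,v\in V.
\end{equation}
Thus $Y$ agrees with $H'$ on $S\times S$ and with $H$ elsewhere. For a matrix $X$ and a nonempty set or multiset $T$ of vertices, write
\[
\overline X(T,v)=\frac1{|T|}\sum_{u\in T}X_{uv},\qquad\text{and put}\qquad q_v=\overline D(V,v).
\]
The following basic assumption is used throughout.
\begin{itemize}
\item[{\bf BA}] For a fixed and known $p\in(0,1)$, we have $q_v\ge p$ for all $v$. Moreover $k\le n/2$, and $k/\log n\to\infty$ as $n\to\infty$.
\end{itemize}
Model (*) is the case where $H$ is the adjacency matrix of the host and $H'$ is that of the complete graph. The condition $q_v\ge p$ then says that $v$ has at least $pn$ non-neighbors. More generally, $H'$ may be any graph in which each vertex has at least $pn$ more neighbors than in $H$. A constant $D$ gives a submatrix of elevated mean in arbitrary bounded noise.

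An event holds \textit{with high probability} if its probability tends to one, uniformly over all $H,H'$ satisfying {\bf BA}. The probability is over $S$ and the random choices of the algorithm.

\subsection{Lower bound on the list size}

The host may contain sets that look exactly like $S$. We therefore ask for a list of sets, one of which equals $S$. In model (*) such a list yields a clique of size $k$, since each entry can be checked. The next theorem shows that the list cannot be short.

\head{Theorem 1:} \textit{Let $p\le1/2$ and $L=\lfloor1/(2p)\rfloor$. Suppose that $k/\log n\to\infty$ and $k\le n^{3/5}$. Suppose that a procedure for model (*) returns at most $\Lambda$ sets, and that for every host satisfying {\bf BA} these include $S$ with probability at least $1/2$. Then there is a constant $c_p>0$ such that, for all large $n$,}
\[
\Lambda\ge c_p\,(n^2/k^3)^L .
\]

\head{Remark:} For $k$ of order $\sqrt n$ the bound is of order $n^{L/2}$. So the exponent in the running time of any list recovery algorithm has to grow as $p$ decreases.

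\section{Estimation scheme}

\subsection{Coordinate selection followed by PCA}

We begin with a simpler scheme, in order to explain the design. As in Alon, Krivelevich and Sudakov (1998), guess a few planted vertices. Flag every vertex that is unusually well connected to them. Most of $S$ is flagged, together with a small fraction of the other vertices. Then compute the principal components of the flagged columns of $Y$.

For the host $G(n,1/2)$ this works. For a general host, the wrongly flagged columns are determined by the host, and they can contribute a number of large eigenvalues that is proportional to $n$. The leading eigenspace is then too large to be a useful filter.

What distinguishes $S$ is that its columns, before the planting, were \textit{typical} columns of the host. We exploit this by sweeping through the columns and maintaining a weighted covariance matrix $M$. Each column has a price, which measures how strongly it points along the large eigenvalues of $M$. Flagged columns of moderate price are added to $M$, and randomly sampled columns of high price are subtracted from it. A potential function shows that few columns can have a high price. Hence most planted columns are added, while a typical host column is almost orthogonal to the leading eigenspace of $M$. When this eigenspace is applied as a filter to an average of a few planted columns, it removes the host and keeps the signal.

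\subsection{Balanced augmented PCA}

Define the constants
\begin{equation}\label{const}
\epsilon=\frac{p^2}{400},\qquad t=\epsilon^4,\qquad\eta=\epsilon^7,\qquad\theta=\epsilon^{-11},\qquad\gamma=\epsilon^{12},\qquad\delta=\gamma^5 ,
\end{equation}
and the quantities
\begin{gather*}
c=\frac kn,\qquad \ell=\Big\lfloor\frac n8\Big\rfloor,\qquad s=c\ell,\qquad\rho=\min\Big\{1,\frac{\delta s^2}{\ell}\Big\},\qquad m=\rho\ell,\\
\lambda=\frac s\epsilon,\qquad\omega=\frac{\epsilon}{\sqrt{\theta s}},\qquad J=\Big\lceil\frac8{p^2}\log\frac8{\eta\rho}\Big\rceil,\qquad J'=\lceil\epsilon^{-2}\rceil .
\end{gather*}
Let $g(x)=1/\max\{t-x,\omega\}$. Functions are applied to symmetric matrices through their eigenvalues. The symbol $\|\cdot\|$ denotes the Euclidean norm or the operator norm, and $\|\cdot\|_F$ the Frobenius norm.

When $c\le\delta$ the scheme is as follows. Steps $2^o$ and $4^o$ run through all the choices that they mention.
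\begin{itemize}
\item[$1^o$] Put the vertices in a uniformly random order. Let $V_0,V_1,V_2,V_3$ be the first four blocks of $\ell$ vertices, and write $V_2=(v_1,\ldots,v_\ell)$. Declare each vertex a \textit{control} with probability $\rho$, independently.

\item[$2^o$] Choose disjoint $J$-subsets $T,T'$ of $V_0$. \textit{Flag} a vertex $v\in V_1\cup V_2$ if
\[
\overline Y(T,v)-\overline Y(T',v)\ge p/2 .
\]
A vertex is \textit{retained} if it is flagged or is a control. Let $U$ and $K$ be the sets of retained vertices in $V_1$ and $V_2$, respectively. For $v\in K$ put $a_v=(Y_{uv}/\lambda)_{u\in U}$.

\item[$3^o$] Start from the $U\times U$ matrices $R_1=I$ and $M_1=0$. For $i=1,\ldots,\ell$, put $G_i=g(M_i)$ and $v=v_i$. If $v\notin K$, leave both matrices unchanged. If $v\in K$, let
\[
h_v=\begin{cases}
+1&\text{if $v$ is flagged and }\|G_iR_ia_v\|^2\le4\theta,\\
-1&\text{if the first case fails and }\|G_iR_ia_v\|^2>\epsilon^2\theta,\\
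0&\text{otherwise,}
\end{cases}
\]
and set
\[
b_v=\frac{R_ia_v}{\sqrt{1+a_v^TR_ia_v}},\qquad R_{i+1}=R_i-b_vb_v^T,\qquad M_{i+1}=M_i+h_vb_vb_v^T .
\]

\item[$4^o$] Choose $\tau\in\{1,\ldots,\ell\}$ and a multiset $T''$ of $J'$ vertices of $V_3$. Compute
\[
\phi=\omega\,G_\tau R_\tau\,\big(\overline Y(T'',u)\big)_{u\in U},\qquad Q=\{u\in U:\phi_u\ge p/2\}.
\]

\item[$5^o$] If $Q$ is nonempty, add to the list the set
\[
\widehat S=\{v\in V:\overline Y(Q,v)-\overline Y(V,v)\ge p/4\}.
\]
\end{itemize}
When $c>\delta$, we draw a random set of $\lceil8\delta^{-1}\epsilon^{-2}\log n\rceil$ vertices and apply $5^o$ to each of its subsets $Q$.

\head{Remark:} By the Sherman--Morrison formula,
\begin{equation}\label{ridge}
R_i=\Big(I+\sum a_va_v^T\Big)^{-1},\qquad\sum b_vb_v^T=I-R_i,
\end{equation}
where the sums are over the retained vertices among $v_1,\ldots,v_{i-1}$. So $b_v$ is a normalized residual of $a_v$ after ridge regression on the earlier columns. This whitening gives $-I\preceq M_i\preceq I$ for every host, and it does so without looking ahead in the sweep.

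\section{Recovery guarantee}

In stating running times we count arithmetic operations, and we treat a spectral decomposition as a polynomial time operation.

\head{Theorem 2:} \textit{Assume (\ref{model}) and {\bf BA}. With high probability, the list produced by the scheme contains $S$. The running time is at most}
\[
n^{C(1+\log_+(n/k^2))},
\]
\textit{where $C$ depends only on $p$.}

\vskip.1in
Applying this to model (*), with $p/2$ in place of $p$, gives the result announced in the introduction.

\head{Corollary 1:} \textit{Fix $a>0$ and $p\in(0,1)$, and let $a\sqrt n\le k\le n/2$. There is a polynomial time algorithm that, in model (*) with any host of maximum degree at most $(1-p)n$, returns with high probability a list of $k$-cliques that contains $S$.}

\vskip.1in
A bound on the average degree is enough for recovering a constant fraction of $S$. The proof is in Section \ref{sec:cor}.

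\head{Corollary 2:} \textit{Fix $a>0$ and $p\in(0,1)$, and let $a\sqrt n\le k\le n/3$. There is a polynomial time algorithm that, in model (*) with any host having at least $pn^2/2$ non-adjacent pairs, finds with high probability a clique of size at least $pk/3$.}

\head{Remark:} The constants in (\ref{const}) were chosen to keep the proof short, and they are far from practical. For $k=o(n)$ the exponent in Theorem 2 is $O(p^{-4}+p^{-2}\log_+(n/k^2))$. At $k$ of order $\sqrt n$, Theorem 1 shows that an exponent of order $1/p$ is necessary.

\head{Remark:} The proof uses in an essential way that the host is fixed before $S$ is drawn. It does not apply to the Feige--Kilian model, whose adversary acts after seeing $S$. Conversely, the results quoted for that model need random edges around $S$, and so they do not apply to (*).

\section{Proof of Theorem 1}

We hide $S$ among overlapping cliques, as Steinhardt (2017) did in a different model. Split $V$ into parts $W_1,\ldots,W_L$ whose sizes differ by at most one. Let $N=\lfloor n^2/(8Lk^2)\rfloor$, and let $S^{(1)}=S,S^{(2)},\ldots,S^{(N)}$ be independent uniform $k$-subsets of $V$. The host consists of all edges between different parts, together with cliques on $S^{(2)},\ldots,S^{(N)}$. It is independent of $S$.

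Since $Nk/n$ is at least of order $n^{2/5}$, Chernoff's bound shows that with probability $1-o(1)$ each vertex lies in at most $2Nk/n$ of the sets. It then has at most $2Nk^2/n\le n/(4L)$ neighbors in its own part, and therefore at least $n/(2L)\ge pn$ non-neighbors. So the procedure succeeds with probability at least $1/2-o(1)$.

Call $S^{(j)}\cap W_l$ a \textit{piece}. The observed graph is a function of the $L$ multisets of pieces, one for each part. Let $N_l$ be the number of $j$ with $|S^{(j)}\cap W_l|=|S\cap W_l|$, and put $x=N/(8L(k+1))$. There are at most $k+1$ possible sizes, so at most $(k+1)x$ indices $j$ belong to size classes with at most $x$ members. By exchangeability $\PP(N_l\le x)\le1/(8L)$. Also, with probability $1-o(1)$ each piece of $S$ has at least $k/(2L)$ vertices and differs from all other pieces, because $N(k/n)^{k/(2L)}\to0$.

Condition on the multisets and on all the sizes $|S^{(j)}\cap W_l|$. The piece $S\cap W_l$ is then a uniform choice among the $N_l$ pieces of its size, independently for different $l$. Hence, for any given set, the conditional probability that $S$ equals this set and has no repeated piece is at most $\prod_lN_l^{-1}$. Altogether,
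\[
\tfrac12-o(1)\le\tfrac18+o(1)+\Lambda x^{-L}.
\]
Thus $\Lambda\ge x^L/4$ for large $n$, which proves the theorem. \hfill$\Box$

\section{Proof of Theorem 2}

The proof has four steps. Section \ref{sec:first} brackets the set of flagged vertices. Section \ref{sec:barrier} shows that almost all planted columns receive weight $+1$. Section \ref{sec:white} shows that, after whitening, the host has almost no effect on vectors supported on $S$. Section \ref{sec:eigen} combines these facts to show that the filter keeps the signal. Until Section \ref{sec:end} we assume that $c\le\delta$ and that $n$ is large.

\subsection{Notation and a reduction}

Put
\[
\delta_n=m/s^2\le\delta,\qquad \bar c=c/\rho=s/m=\max\{c,1/(\delta s)\}\le\delta .
\]
Note that $s/\log n\to\infty$, that $m\to\infty$, and that $\omega<t$. Let $S_1=S\cap V_1$ and $S_3=S\cap V_3$, and let $S_2$ be the set of planted vertices among $v_1,\ldots,v_{\lfloor\ell/2\rfloor}$. The main task is to prove the following.

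\head{Proposition 1:} \textit{With high probability, one of the sets $Q$ computed in $4^o$ satisfies $|Q\,\triangle\,S_1|\le ps/50$.}

\vskip.1in
We attach the labels $\sigma$ to positions in the random order. The set of planted positions is a uniform $k$-subset, independent of the order. The event in Proposition 1 involves only the labels of the first $4\ell\le n/2$ positions. At a configuration with $j$ ones, the likelihood ratio of these labels with respect to independent Bernoulli$(c)$ labels is
\[
\frac{\PP(\mathrm{Bin}(n-4\ell,c)=k-j)}{\PP(\mathrm{Bin}(n,c)=k)} .
\]
By Stirling's formula the numerator is $O(k^{-1/2})$ and the denominator is of order $k^{-1/2}$, so the ratio is bounded. \textit{In proving Proposition 1 we may and do take these labels to be independent Bernoulli$(c)$ variables, independent of the order and of the controls.}

\subsection{First stage coordinate selection}\label{sec:first}

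For a pair $(T,T')$, define the set of \textit{bad} vertices by
\[
\cB=\big\{v\in V:\ \overline H(T,v)-\overline H(T',v)\ge p/2\ \text{ or }\ \overline{H'}(T,v)-\overline H(T',v)<p/2\big\}.
\]
Suppose that $T\subset S$ and $T'\cap S=\emptyset$. The statistic in $2^o$ is then the first of these differences if $\sigma_v=0$, and the second if $\sigma_v=1$. So, given $T$ and $T'$, the flag of $v$ depends only on $v$ and $\sigma_v$. Within $V_1\cup V_2$ we have the bracketing relation
\begin{equation}\label{bracket}
S\setminus\cB\ \subset\ \{\text{flagged vertices}\}\ \subset\ S\cup\cB .
\end{equation}

\head{Lemma 1:} \textit{There is a choice of $(T,T')$, depending only on $H$, $H'$ and the vertices and labels in $V_0$, such that the following hold with high probability.
\begin{itemize}
\item[(a)] $T\subset S$, $T'\cap S=\emptyset$ and $|\cB|\le\eta\rho n$.
\item[(b)] Each of $V_1,V_2,V_3$ has between $s/2$ and $2s$ planted vertices, at most $2m$ controls, at most $2\eta m$ bad vertices, and at most $2\eta s$ bad planted vertices. Also $|S_2|\ge s/3$.
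\item[(c)] For $j=1,2,3$ and all $v\in V$, we have $|\overline H(S_j,v)-\overline H(V,v)|\le\epsilon$ and $|\overline D(S_j,v)-q_v|\le\epsilon$.
\end{itemize}}

\noindent{\bf Proof:} Suppose first that $T$ and $T'$ consist of independent uniform vertices. Since $q_v\ge p$, a vertex $v$ is bad only if one of four one-sided deviations of size $p/4$ occurs. By Hoeffding's inequality this has probability at most $4e^{-Jp^2/8}\le\eta\rho/2$. Hence $|\cB|\le\eta\rho n$ with probability at least $1/2$.

Since $J=O(\log n)$, there are integers $N\to\infty$ with $NJ=o(s)$ and $(NJ)^2=o(n)$. With high probability $V_0$ has at least $NJ$ planted and $NJ$ unplanted positions. Use the first of these to form $N$ disjoint pairs $(T,T')$. The vertices in these positions are within $o(1)$, in total variation, of independent uniform vertices. So with high probability some pair satisfies (a), and we take the first such pair.

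Given $V_0$, the expected numbers of bad vertices and of bad planted vertices in another block are at most $\frac87\eta m$ and $\frac87\eta s$. Every count in (b) has variance at most its mean, so (b) follows from Chebyshev's inequality.

Given only the labels of the positions, each $S_j$ is a uniform subset of $V$ of its size. If this size is at least $s/3$, the inequality of Hoeffding (1963) for sampling without replacement bounds the probability that (c) fails for $S_j$ by $4ne^{-\epsilon^2s/6}=o(1)$. \hfill$\Box$

\vskip.1in
From now on we follow the run of the scheme that uses this pair $(T,T')$. Since $s=\bar cm\le\eta m$, Lemma 1 and (\ref{bracket}) show that each of $V_1,V_2$ has at most $4\eta m$ flagged vertices, and that
\begin{equation}\label{sizes}
|U|\le3m,\qquad|K|\le3m .
\end{equation}
For any vertex $v$ define vectors in $\RR^U$ by
\[
a_v^0=(H_{uv}/\lambda)_{u\in U},\qquad d_v=(\sigma_uD_{uv})_{u\in U},\qquad\Delta_v=\sigma_vd_v/\lambda .
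\]
Then $a_v=a_v^0+\Delta_v$ for $v\in K$. Let $A$, $A^0$, $\Delta$ and $B$ be the $U\times K$ matrices with columns $a_v$, $a_v^0$, $\Delta_v$ and $b_v$. By (\ref{sizes}), every row and every column of $A$, $A^0$ and $\Delta$ has squared norm at most $3m/\lambda^2\le\delta_n$. By (\ref{ridge}) and Lemma 1(b),
\begin{equation}\label{norms}
\|B\|\le1,\qquad\|b_v\|^2\le\delta,\qquad\|d_v\|^2\le2s,\qquad\|\Delta\|_F\le2\epsilon .
\end{equation}

\subsection{The barrier}\label{sec:barrier}

Define
\[
\psi(x)=g(x)+\omega^{-2}(x-t+\omega)_+,\qquad\Phi(M)=\tr\psi(M).
\]
The function $\psi$ equals $1/(t-x)$ for $x\le t-\omega$, and it continues along the tangent line beyond that point. It is positive, increasing and $\omega^{-2}$-Lipschitz, and $\psi(x)\le1/(t-x)$ for all $x<t$.

\head{Lemma 2:} \textit{Let $M$ be symmetric, $G=g(M)$ and $h=\pm1$. If $h\,b^TGb<1$, then}
\[
\Phi(M+hbb^T)\le\Phi(M)+\frac{h\|Gb\|^2}{1-h\,b^TGb}.
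\]

\noindent{\bf Proof:} Let $P=(M-(t-\omega)I)_+$ and $M'=M+hbb^T$. Then $tI-(M-P)=G^{-1}$ and $\Phi(M)=\tr G+\omega^{-2}\tr P$. The ordered eigenvalues of $M'$ are at least those of $M'-P$, and the differences add up to $\tr P$. Hence $\Phi(M')\le\Phi(M'-P)+\omega^{-2}\tr P$. By hypothesis the matrix $tI-(M'-P)=G^{-1}-hbb^T$ is positive definite. Therefore $\Phi(M'-P)\le\tr(G^{-1}-hbb^T)^{-1}$, and the Sherman--Morrison formula gives the claim. \hfill$\Box$

\vskip.1in
Call a vertex $v$ \textit{expensive at time $i$} if $\|G_iR_ia^0_v\|^2>\epsilon^2\theta$. The definition uses the host column $a_v^0$. For a vertex that has not yet been swept, it does not involve the label of that vertex.

\head{Lemma 3:} \textit{With high probability the following hold.
\begin{itemize}
\item[(a)] All but at most $3\epsilon^4s$ planted vertices of $V_2$ are retained and have $h_v=1$.
\item[(b)] There is a time $\tau\in(\ell/2,\ell]$ at which at most $9\epsilon^4s$ vertices of $S_3$ are expensive.
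\end{itemize}}

\noindent{\bf Proof:} We first count the steps with $h_v=-1$, on the event of Lemma 1. If $h_v=1$, then $\|G_ib_v\|^2\le4\theta$ and $b_v^TG_ib_v\le2\sqrt{\delta\theta}\le1/2$. By Lemma 2 the potential $\Phi$ increases by at most $8\theta$. There are at most $4\eta m$ such steps. If $h_v=-1$, then $z=\|G_ib_v\|$ satisfies $z^2\ge\epsilon^2\theta/2$, and $\Phi$ decreases by at least $z^2/(1+\sqrt\delta z)$. This expression is increasing in $z$, so it is at least $\epsilon^2\theta/3$. The potential is nonnegative, and it starts at $|U|/t\le3\eta\theta m$. Hence the number of steps with $h_v=-1$ is at most
\begin{equation}\label{neg}
\frac{3\eta\theta m+32\eta\theta m}{\epsilon^2\theta/3}=105\,\epsilon^5m .
\end{equation}

Reveal everything about $V_0$ and $V_1$. Then, for $i=1,\ldots,\ell$ in turn, reveal first the vertex $v_i$, and afterwards its label and its control indicator $r_i$. Let $e_i$ indicate that $v_i$ is expensive at time $i$. Let $\pi_i$ be the proportion of vertices that are expensive at time $i$, among those outside $V_0\cup V_1\cup\{v_1,\ldots,v_{i-1}\}$. The three sums
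\begin{equation}\label{mart}
\sum_ie_i\big[(1-\sigma_{v_i})r_i-(1-c)\rho\big],\qquad\sum_ie_i(\sigma_{v_i}-c),\qquad\sum_i(e_i-\pi_i)
\end{equation}
are sums of martingale differences, with variances at most $m$, $s$ and $\ell$. With high probability they are $o(m)$, $o(s)$ and $o(\ell)$, respectively.

An unplanted control $v_i$ with $e_i=1$ is either bad, or is unflagged and so receives weight $-1$. By (\ref{neg}) there are at most $105\epsilon^5m+2\eta m\le106\epsilon^5m$ such vertices. The first sum in (\ref{mart}) now gives
\[
\sum_ie_i\le200\,\epsilon^5\ell\le\epsilon^4\ell .
\]
The other two sums give $\sum_ie_i\sigma_{v_i}\le2\epsilon^4s$ and $\sum_i\pi_i\le2\epsilon^4\ell$.

Let $v=v_i$ be planted and not bad, with $e_i=0$. It is flagged, and since $\|G_iR_i\|\le1/\omega$,
\[
\|G_iR_ia_v\|\le\epsilon\sqrt\theta+\frac{\sqrt{2s}}{\omega\lambda}=(\epsilon+\sqrt2)\sqrt\theta\le2\sqrt\theta .
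\]
So $h_v=1$. This is the step that needs the cap on the slope of $\psi$. The number of other planted vertices in $V_2$ is at most $2\epsilon^4s+2\eta s\le3\epsilon^4s$, which proves (a).

Let $\tau$ minimize $\pi_i$ over $i>\ell/2$, so that $\pi_\tau\le4\epsilon^4$. At most $4\epsilon^4n$ vertices outside $V_0\cup V_1\cup V_2$ are expensive at time $\tau$. Given all that has been revealed, $V_3$ is a uniform sample from at least $n/2$ remaining vertices, and its labels are independent Bernoulli$(c)$. The number of vertices of $S_3$ that are expensive at time $\tau$ thus has conditional mean and variance at most $8\epsilon^4s$. Chebyshev's inequality gives (b). \hfill$\Box$

\subsection{Effect of the host on the planted coordinates}\label{sec:white}

Let $E$ and $F$ be the coordinate projections of $\RR^U$ and $\RR^K$ onto the planted vertices, so that $\Delta=E\Delta F$. For $1\le i\le\ell+1$, let $C_i$ be the coordinate projection of $\RR^K$ onto $K\cap\{v_1,\ldots,v_{i-1}\}$. Let $P_i$ and $P_i'$ project onto the spans of the left and the right singular vectors of $A^0C_i$ whose singular values exceed $\gamma$. For $v=v_i\in K$ put $\beta_v=R_ia_v^0$.

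The next lemma says that the large singular directions of the host avoid $S$. It is a random restriction estimate of the kind studied by Bourgain and Tzafriri (1991). No logarithmic factor is lost at $k$ of order $\sqrt n$, because the sampling rate $\bar c$ is then polynomially small.

\head{Lemma 4:} \textit{With high probability,}
\[
\max_i\|P_iE\|\le\gamma,\qquad\max_i\|P_i'F\|\le\gamma,\qquad\Big\|\sum_{v\in K}\sigma_v\beta_v\beta_v^T\Big\|\le\gamma^2 .
\]

\noindent{\bf Proof:} Condition on the order, on the labels in $V_0$, and on $U$ and $K$, and suppose that Lemma 1(a) and (\ref{sizes}) hold. This fixes $A^0$. Whether a vertex is retained depends only on its own label and control indicator. The labels in $U\cup K$ therefore remain independent. Each vertex is retained with probability at least $\rho$, so each of these labels equals one with conditional probability at most $c/\rho=\bar c$.

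Let $x_u$ be column $u$ of $P_i$. Since $\gamma^2P_i\preceq A^0(A^0)^T$, we have $\|x_u\|^2\le\delta_n/\gamma^2$. Moreover $\|P_iE\|^2=\|\sum_u\sigma_ux_ux_u^T\|$, and the expectation of this sum is at most $\bar cI$. By Lemma 7 in the Appendix,
\[
\PP(\|P_iE\|>\gamma)\le3m\,(e\bar c/\gamma^2)^{\gamma^4/\delta_n}.
\]
The same bound holds for $P_i'F$. There are at most $3m+1$ distinct matrices $C_i$.

For the third claim, reveal the labels in $U$, and then those in $K$ in the order of the sweep. The vector $\beta_v$ is known before $\sigma_v$ is revealed, and $\|\beta_v\|^2\le\delta_n$. Write $\beta_v=R_ia_v-R_i\Delta_v$. The matrix with columns $R_ia_v$ has norm at most $\sqrt2\|B\|\le\sqrt2$. The matrix with columns $R_i\Delta_v$ has norm at most $\|\Delta\|_F$. So on the event $\|\Delta\|_F\le1$, which has high probability, $\sum_{v\in K}\beta_v\beta_v^T\preceq6I$. By Lemma 7, the probability that this event holds and the third claim fails is at most $3m(6e\bar c/\gamma^2)^{\gamma^2/\delta_n}$.

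Since $\bar c\le\gamma^5$, we have $6e\bar c/\gamma^2\le\sqrt{\bar c}$. Put $y=\gamma^4/(2\delta_n)\ge1/(2\gamma)$, and note that $m=\bar c^{-2}\delta_n^{-1}$. The sum of all the bounds above is at most a constant times
\[
m^2\bar c^{\,y}=\delta_n^{-2}\bar c^{\,y-4}\le\delta_n^{-2}\,2^{5-y}\,\bar c=O(\delta_n\bar c)=O(1/s).
\]
Here we used that $\delta_n^{-3}2^{-y}$ is bounded by a constant depending only on $\gamma$. \hfill$\Box$

\vskip.1in
We now compare the whitening with what it would be if the host were zero. Put
\[
R_i^*=(I+\Delta C_i\Delta^T)^{-1},\qquad b_v^*=\frac{R_i^*\Delta_v}{\sqrt{1+\Delta_v^TR_i^*\Delta_v}}\quad(v=v_i\in K),
\]
and let $B^*$ have columns $b_v^*$. Then $R_i^*$ commutes with $E$, and $B^*=EB^*F$. As in (\ref{ridge}), we have $B^*C_i(B^*)^T=I-R_i^*$, so that $\|B^*\|\le1$.

\head{Lemma 5:} \textit{On the events of Lemmas 1 and 4,}
\[
\max_i\|(R_i-R_i^*)E\|\le6\gamma,\qquad\|BF-B^*\|\le2\gamma,\qquad\|EB-B^*\|\le4\sqrt\gamma .
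\]

\noindent{\bf Proof:} Fix $i$. In this paragraph only, write $A,A^0,\Delta$ for $AC_i,A^0C_i,\Delta C_i$. Let $x$ be a unit vector in the range of $E$, and put
\[
y=R_i^*x,\qquad f=\Delta^Ty,\qquad y'=(I-P_i)y .
\]
Then $y=Ey$ and $f=Ff$, both have norm at most one, and $y+\Delta f=x$. By Lemma 4, $\|y'-y\|\le\gamma$ and $\|P_i'f\|\le\gamma$. The vector
\[
\xi=A^Ty'-f=(A^0)^Ty'+\Delta^T(y'-y)
\]
has norm at most $2\gamma$, by the definition of $P_i$. Now
\[
(I+AA^T)y'=y'+Af+A\xi=x+(y'-y)+A^0(I-P_i')f+(A-\Delta)P_i'f+A\xi .
\]
Multiply by $R_i=(I+AA^T)^{-1}$, and use $\|R_i\|\le1$ and $\|R_iA\|\le1/2$. This gives
\[
\|y'-R_ix\|\le\gamma+\gamma+\tfrac32\gamma+\gamma .
\]
Hence $\|y-R_ix\|\le6\gamma$, which is the first claim.

For a planted $v=v_i\in K$ we have $b_v=\kappa_v(\beta_v+R_i\Delta_v)$ and $b_v^*=\kappa_v^*R_i^*\Delta_v$, with scalars $\kappa_v,\kappa_v^*\in[1-\delta,1]$. So
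\[
b_v-b_v^*=\kappa_v\beta_v+\kappa_v(R_i-R_i^*)\Delta_v+(\kappa_v-\kappa_v^*)R_i^*\Delta_v .
\]
The first terms form a matrix of norm at most $\gamma$, by Lemma 4. The other terms form a matrix of Frobenius norm at most $(6\gamma+\delta)\|\Delta\|_F\le\gamma$. This is the second claim.

Finally, let $x$ be a unit vector in the range of $E$. The first claim with $i=\ell+1$ gives
\[
\|B^Tx\|^2=1-x^TR_{\ell+1}x\le\|(B^*)^Tx\|^2+6\gamma .
\]
The second claim gives $\|FB^Tx\|^2\ge\|(B^*)^Tx\|^2-4\gamma$. Subtracting, $\|(I-F)B^Tx\|^2\le10\gamma$. Therefore $\|EB-B^*\|\le\sqrt{10\gamma}+2\gamma\le4\sqrt\gamma$. \hfill$\Box$

\subsection{Eigen-analysis of $M_\tau$}\label{sec:eigen}

In this section we work on the events of Lemmas 1, 3 and 4, with $\tau$ as in Lemma 3(b). The signal that the filter should keep is
\[
w=(\sigma_uq_u)_{u\in U},\qquad\|w\|^2\le2s .
\]
Write $\bar d(X)$ for the average of $d_v$ over $v\in X$. Removing a fraction at most $\epsilon$ of a collection of numbers in $[-1,1]$ changes their average by at most $2\epsilon$. By Lemma 1(c) and the symmetry of $D$, it follows that for $j=2,3$,
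\begin{equation}\label{avg}
\|\bar d(X)-w\|\le3\epsilon\sqrt{2s}\qquad\text{whenever }X\subset S_j\text{ and }|X|\ge(1-\epsilon)|S_j| .
\end{equation}

\head{Lemma 6:} \textit{We have $\|(I-\omega G_\tau)w\|\le10\epsilon\sqrt s$.}

\vskip.1in\noindent{\bf Proof:} Let $Z=\operatorname{diag}(h_v)\,C_\tau$, so that $M_\tau=BZB^T$. Put $M^*=B^*C_\tau(B^*)^T=I-R_\tau^*$. Since $Z$ commutes with $F$,
\[
M_\tau E-M^*=BZ(EB-B^*)^T+(BF-B^*)Z(B^*)^T+B^*(Z-C_\tau)(B^*)^T .
\]
By Lemma 5 the first two terms have total norm at most $5\sqrt\gamma=5\epsilon^6$. Only planted vertices with $h_v\ne1$ contribute to the last term, and each contributes at most $2\|b_v^*\|^2\le4\epsilon^2/s$. By Lemma 3(a),
\begin{equation}\label{close}
\|M_\tau E-M^*\|\le5\epsilon^6+12\epsilon^6\le\epsilon t .
\end{equation}

Let $\Pi$ be the spectral projection of $M_\tau$ for $(-\infty,t)$, and let $\Pi^*$ be that of $M^*$ for $[2t,\infty)$. Note that $\Pi^*=E\Pi^*$. We bound $X=\Pi\,\Pi^*$ by the argument of Davis and Kahan (1970). We have
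\[
X(M^*+I)=(M_\tau+I)X-\Pi(M_\tau E-M^*)\Pi^* .
\]
The left side has norm at least $(1+2t)\|X\|$. Since $M_\tau+I\succeq0$, the right side has norm at most $(1+t)\|X\|+\epsilon t$, by (\ref{close}). Hence $\|\Pi\,\Pi^*\|\le\epsilon$.

Next we show that $w$ is close to the range of $\Pi^*$. Let $S_2'=S_2\cap K$. A planted vertex that is not retained is bad, so $|S_2'|\ge(1-\epsilon)|S_2|\ge s/4$. All of $S_2'$ is swept before time $\tau$. Thus $\bar d(S_2')=\lambda\Delta C_\tau f$ for a vector $f$ of norm $|S_2'|^{-1/2}\le2/\sqrt s$. The matrix $M^*$ is obtained from $\Delta C_\tau\Delta^T$ by applying the function $x/(1+x)$, and $\|\Delta\|\le1$. Therefore $\|(I-\Pi^*)\Delta C_\tau\|\le2\sqrt t$, and
\[
\|(I-\Pi^*)\bar d(S_2')\|\le4\lambda\sqrt{t/s}=4\epsilon\sqrt s .
\]
Together with (\ref{avg}), this gives
\begin{align*}
\|\Pi w\|&\le\|w-\bar d(S_2')\|+\|(I-\Pi^*)\bar d(S_2')\|+\|\Pi\,\Pi^*\|\,\|\bar d(S_2')\|\\
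&\le(3\sqrt2+4+\sqrt2)\,\epsilon\sqrt s\le10\epsilon\sqrt s .
\end{align*}
The function $\omega g$ takes values in $[0,1]$ and equals one on $[t,\infty)$. So $\|(I-\omega G_\tau)w\|\le\|\Pi w\|$. \hfill$\Box$

\vskip.12in\noindent{\bf Proof of Proposition 1:} Let $S_3'$ consist of the vertices of $S_3$ that are not expensive at time $\tau$. By Lemma 3(b), $|S_3'|\ge(1-\epsilon)|S_3|$. The average of $d_v$ over $J'$ independent uniform members of $S_3'$ has expected squared distance at most $2s/J'$ from $\bar d(S_3')$. By (\ref{avg}), some multiset $T''$ of $J'$ vertices of $S_3'$ therefore satisfies
\[
\|\bar d(T'')-w\|\le4\epsilon\sqrt{2s}.
\]
Consider step $4^o$ with this $\tau$ and this $T''$. Since $T''$ consists of planted vertices,
\[
\phi-w=\frac{\omega\lambda}{J'}\sum_{v\in T''}G_\tau R_\tau a_v^0+\omega G_\tau R_\tau\big(\bar d(T'')-w\big)+\omega G_\tau(R_\tau-I)w+(\omega G_\tau-I)w .
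\]
No vertex of $T''$ is expensive, so the first term has norm at most $\omega\lambda\epsilon\sqrt\theta=\epsilon\sqrt s$. The second has norm at most $4\epsilon\sqrt{2s}$. For the third, Lemma 5 gives $\|(R_\tau-I)E\|\le6\gamma+\|\Delta\|^2\le6\gamma+4\epsilon^2$, so its norm is at most $\epsilon\sqrt s$. The fourth is bounded by Lemma 6. In total,
\[
\|\phi-w\|\le20\epsilon\sqrt s .
\]
The entries of $w$ are at least $p$ on $S\cap U$, and zero elsewhere. Each vertex of $Q\,\triangle\,(S\cap U)$ thus contributes at least $p^2/4$ to $\|\phi-w\|^2$. There are at most $1600\epsilon^2s/p^2=p^2s/100$ such vertices. By (\ref{bracket}) and Lemma 1(b), $|S_1\setminus U|\le2\eta s$. Hence $|Q\,\triangle\,S_1|\le ps/50$. \hfill$\Box$

\subsection{Completion of the proof of Theorem 2}\label{sec:end}

We return to the model in which $S$ has exactly $k$ elements. By the bound on the likelihood ratio, Lemma 1 and Proposition 1 hold in this model. By Hoeffding's inequality, with high probability we also have $|\overline D(S,v)-q_v|\le\epsilon$ for all $v$. From (\ref{model}),
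\[
\overline Y(S_1,v)=\overline H(S_1,v)+\sigma_v\overline D(S_1,v),\qquad\overline Y(V,v)=\overline H(V,v)+c\,\sigma_v\overline D(S,v).
\]
Let $Q$ be the set given by Proposition 1. The uniform distributions on $Q$ and on $S_1$ are at total variation distance at most $|Q\,\triangle\,S_1|/|S_1|\le p/25$. Using Lemma 1(c), we obtain for every $v\in V$ that
\begin{equation}\label{vote}
\big|\overline Y(Q,v)-\overline Y(V,v)-(1-c)q_v\sigma_v\big|\le\frac p{25}+3\epsilon<\frac p4 .
\end{equation}
Since $(1-c)q_v\ge p/2$, step $5^o$ returns exactly $S$.

Now suppose that $c>\delta$, and let $Q$ be the set of planted vertices in the random sample. With high probability $|Q|\ge4\epsilon^{-2}\log n$. Given its size, $Q$ is a uniform subset of $V$. It therefore satisfies the two bounds of Lemma 1(c), except with probability at most $4/n$. So (\ref{vote}) holds again, and $5^o$ returns $S$.

It remains to bound the running time. If $c>\delta$, there are polynomially many subsets to try. If $c\le\delta$, there are at most $n^{2J+J'+1}$ choices of $(T,T',\tau,T'')$, and each takes polynomial time. Since $s^2/\ell\ge k^2/(9n)$ for large $n$, we have $\log(1/\rho)\le\log(9/\delta)+\log_+(n/k^2)$. Thus $2J+J'$ is at most a constant, depending on $p$, times $1+\log_+(n/k^2)$. \hfill$\Box$

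\section{Appendix}

\subsection{Deviation of the largest eigenvalue}

The following matrix Chernoff bound for adapted sequences is due to Tropp (2011a, 2011b). We write $\EE_{j-1}$ for the conditional expectation given the past.

\head{Lemma 7:} \textit{Let $X_1,\ldots,X_N$ be an adapted sequence of positive semidefinite $d\times d$ matrices with $\|X_j\|\le r$. Then, for $x\ge\mu>0$,}
\[
\PP\Big(\Big\|\sum_jX_j\Big\|\ge x\ \text{ and }\ \Big\|\sum_j\EE_{j-1}X_j\Big\|\le\mu\Big)\le d\,\Big(\frac{e\mu}x\Big)^{x/r}.
\]

\subsection{Proof of Corollary 2}\label{sec:cor}

In the complement of the host, repeatedly delete a vertex of degree less than $pn/2$. Fewer than $pn^2/2$ edges are removed, so a nonempty set $W_0$ remains. Each vertex of $W_0$ has at least $pn/2$ non-neighbors in $W_0$. In particular $|W_0|\ge pn/2$.

Draw a random set $Z$ of $\lceil C'\log n\rceil$ vertices, where $C'$ is large in terms of $p$. Put $z=|Z\setminus S|$ and $Z'=(Z\setminus S)\cap W_0$. With high probability $z\ge|Z|/2$. Define
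\[
W=\{v\notin Z:\ v\text{ has at least }pz/3\text{ non-neighbors in }Z'\}.
\]
As $Z'$ avoids $S$, these non-neighbors are the same in the host and in the observed graph. Given $z$, the set $Z\setminus S$ is a uniform subset of $V$. Hoeffding's inequality, with deviation $p/12$, shows that with high probability $W_0\setminus Z\subset W$, and every $v\in W$ has at least $pn/4$ non-neighbors in $W_0$ in the host. Then $|W|\ge pn/2-|Z|$, and every $v\in W$ has at least $pn/5$ non-neighbors in $W$ in the host.

The set $W$ is determined by the host, $Z$ and $S\cap Z$. Given these and $k'=|S\cap W|$, the set $S\cap W$ is a uniform $k'$-subset of $W$. With high probability $k'=(1+o(1))k|W|/n$, so that $pk/3\le k'\le|W|/2$. Theorem 2, applied to the graph induced on $W$ with $p/5$ in place of $p$, then produces in polynomial time a list containing $S\cap W$. The algorithm tries all the polynomially many values of $(z,Z',k')$ with $pk/3\le k'\le|W|/2$, and it returns the largest clique that appears in any of the lists. \hfill$\Box$

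\section*{References}

\begin{enumerate}
\item Agrimonti, F., Bressan, M. and d'Orsi, T. (2025): On finding randomly planted cliques in arbitrary graphs, \textit{APPROX/RANDOM 2025}, LIPIcs {\bf 353}, article 11.
\item Alon, N., Krivelevich, M. and Sudakov, B. (1998): Finding a large hidden clique in a random graph, \textit{Random Structures and Algorithms}, {\bf 13}, 457--466.
\item Barak, B., Hopkins, S., Kelner, J., Kothari, P. K., Moitra, A. and Potechin, A. (2019): A nearly tight sum-of-squares lower bound for the planted clique problem, \textit{SIAM Journal on Computing}, {\bf 48}, 687--735.
\item Batson, J., Spielman, D. A. and Srivastava, N. (2012): Twice-Ramanujan sparsifiers, \textit{SIAM Journal on Computing}, {\bf 41}, 1704--1721.
\item B{\l}asiok, J., Buhai, R.-D., Kothari, P. K. and Steurer, D. (2024): Semirandom planted clique and the restricted isometry property, arXiv:2404.14159.
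\item Bourgain, J. and Tzafriri, L. (1991): On a problem of Kadison and Singer, \textit{Journal f\"ur die reine und angewandte Mathematik}, {\bf 420}, 1--43.
\item Buhai, R.-D., Kothari, P. K. and Steurer, D. (2023): Algorithms approaching the threshold for semi-random planted clique, \textit{STOC 2023}, 1918--1926.
\item Cohen, M. B., Musco, C. and Pachocki, J. (2016): Online row sampling, \textit{APPROX/RANDOM 2016}.
\item David, R. and Feige, U. (2016): On the effect of randomness on planted 3-coloring models, \textit{STOC 2016}.
\item Davis, C. and Kahan, W. M. (1970): The rotation of eigenvectors by a perturbation III, \textit{SIAM Journal on Numerical Analysis}, {\bf 7}, 1--46.
\item Deshpande, Y. and Montanari, A. (2015): Finding hidden cliques of size $\sqrt{N/e}$ in nearly linear time, \textit{Foundations of Computational Mathematics}, {\bf 15}, 1069--1128.
\item Feige, U. (2021): Introduction to semirandom models, in \textit{Beyond the Worst-Case Analysis of Algorithms}, Ed. Roughgarden, T., Cambridge University Press.
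\item Feige, U. and Grinberg, V. (2020): How to hide a clique?, \textit{ICALP 2020}, LIPIcs {\bf 168}, article 44.
\item Feige, U. and Kilian, J. (2001): Heuristics for semirandom graph problems, \textit{Journal of Computer and System Sciences}, {\bf 63}, 639--671.
\item Feige, U. and Krauthgamer, R. (2000): Finding and certifying a large hidden clique in a semirandom graph, \textit{Random Structures and Algorithms}, {\bf 16}, 195--208.
\item Guruswami, V. and Wang, H.-P. (2025): Semirandom planted clique via 1-norm isometry property, arXiv:2506.17916.
\item Hoeffding, W. (1963): Probability inequalities for sums of bounded random variables, \textit{Journal of the American Statistical Association}, {\bf 58}, 13--30.
\item Jerrum, M. (1992): Large cliques elude the Metropolis process, \textit{Random Structures and Algorithms}, {\bf 3}, 347--359.
\item Ku\v{c}era, L. (1995): Expected complexity of graph partitioning problems, \textit{Discrete Applied Mathematics}, {\bf 57}, 193--212.
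\item Kunisky, D. and Mao, S. (2026): Improved polynomial-time algorithms for detecting and recovering planted $\Theta(\sqrt n)$-cliques, arXiv:2609.24780.
\item Paul, D. and Johnstone, I. M. (2012): Augmented sparse principal component analysis for high dimensional data, arXiv:1202.1242.
\item Srivastava, N. and Vershynin, R. (2013): Covariance estimation for distributions with $2+\varepsilon$ moments, \textit{Annals of Probability}, {\bf 41}, 3081--3111.
\item Steinhardt, J. (2017): Does robustness imply tractability? A lower bound for planted clique in the semi-random model, arXiv:1704.05120.
\item Tropp, J. A. (2011a): Freedman's inequality for matrix martingales, \textit{Electronic Communications in Probability}, {\bf 16}, 262--270.
\item Tropp, J. A. (2011b): User-friendly tail bounds for matrix martingales, \textit{ACM Report 2011-01}, California Institute of Technology.
\end{enumerate}

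\end{document}
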